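\documentclass[letterpaper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\delb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
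\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{On hermitian-holomorphic classes of proper maps, the determinant
of cohomology, and the Liouville action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact Riemann surface the Liouville action is a cup product in
hermitian-holomorphic Deligne cohomology, and it is the logarithm of a
norm on a determinant of cohomology.

We extend this to every proper holomorphic map of complex manifolds. The
relative dimension $n$ is arbitrary, the fibers may be singular, and no
projectivity or K\"ahler hypothesis is made. The fiber integral of the
cup product of line bundles $L_0,\dots,L_n$ equals the determinant of
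the cohomology of $\prod(1-L_j^{-1})$ in the Picard group, with no torsion
ambiguity. The corresponding Liouville action is the logarithm of a
spectrally defined norm, continuous across singular fibers of dimension $n$.

As a consequence, the Grothendieck--Riemann--Roch formula for the
determinant of cohomology of a vector bundle holds in the rational Picard
group for every such map.
\end{abstract}

\tableofcontents

\section{Introduction}

The hyperbolic metric of a compact Riemann surface is the critical point
of the Liouville action. The Lagrangian of this functional depends on a
local coordinate, so it must be completed to a \v{C}ech--de~Rham cocycle
before it can be integrated, see \cite{TT}. Aldrovandi \cite{Ald1} found
the geometric meaning of this cocycle. Apart from the area term, it is the
square of the metrized tangent bundle in hermitian-holomorphic Deligne
cohomology. More generally, the cup product of two hermitian line bundles
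on the surface is a cocycle of Liouville type \cite[Theorem 5.1]{Ald1},
and its evaluation is the logarithm of a norm on their Deligne pairing
\cite[Theorem 5.5]{Ald1}. The second statement goes back to Brylinski
\cite{Bry}. The Deligne pairing is in turn a determinant of cohomology
\cite{Del}.

These results have been extended in several directions within projective
geometry. Metrics with good singularities on a curve are treated in
\cite{Ald2}, and a categorical version for smooth families of curves is
given in \cite{AR}. For projective morphisms of higher relative dimension
the pairing and its metric are due to Elkik and Zhang \cite{Elk,Zh}, and
the description as a determinant to Ducrot \cite{Duc}, see also \cite{BE}.
Eriksson and Freixas i Montplet \cite{EF} have since obtained a functorial
Riemann--Roch isomorphism. These constructions of the pairing use
rational sections and their divisors. A line bundle on a compact complex
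manifold may have no nonzero meromorphic section, although both the cup
product and the determinant of cohomology remain defined.

For arbitrary holomorphic maps of compact complex manifolds, the
Riemann--Roch theorem is known in Hodge cohomology \cite{OTT}, see also
\cite{ClS}, and in Bott--Chern cohomology, by Bismut \cite{Bis} and
Bismut, Shen and Wei \cite{BSW}. Neither theory determines the determinant
of cohomology as a line bundle, since neither detects flat unitary
bundles. In rational Deligne cohomology, Grivaux \cite{Gri} proved the
theorem for projective morphisms and left general maps open. For K\"ahler
submersions one also has the curvature and holonomy theorems of
\cite{BGS,BF} and the index theorem of \cite{FL}. Our concern is with
maps outside these classes.

In this paper we remove the restrictions on the map. Let $\pi\colon X\to S$
be any proper holomorphic map of connected complex manifolds, with
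$n=\dim X-\dim S\ge0$, and let $L_0,\dots,L_n$ be holomorphic line bundles
on $X$. Our main result, Theorem~\ref{thm:main}, states that
\begin{equation}\label{eq:intro1}
 \det R\pi_*\prod_{j=0}^n(1-L_j^{-1})
 =\int_\pi c_1(L_0)\cup\dots\cup c_1(L_n)
 \qquad\text{in }\Pic(S)=H^2_\cD(S,\ZZ(1)).
\end{equation}
It also has a hermitian part. Suppose the $L_j$ carry smooth metrics. Near
a fiber of dimension $n$, smooth or not, the Deligne cocycle of the cup
product can be trivialized. A trivialization $b$ defines a Liouville
action $\cS_b$, which is a function on the base. We attach to $b$ a
holomorphic frame $\be_b$ of the determinant of cohomology, and we prove
\begin{equation}\label{eq:intro2}
 \cS_b=\log\|\be_b\|^2,
\end{equation}
where the norm is a limit of metrics of Quillen type. When $X$ is a curve
and $S$ a point, this is the situation of \cite{Ald1}.

We then extend \eqref{eq:intro1} to singular total spaces
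(Proposition~\ref{prop:sing}). Finally, we prove that for every proper
holomorphic map of complex manifolds and every holomorphic vector bundle $E$,
\begin{equation}\label{eq:intro3}
 \det R\pi_*E=\int_\pi\bigl[\ch(E)\Td(TX-\pi^*TS)\bigr]_{n+1}
 \qquad\text{in }\Pic(S)\otimes\QQ
\end{equation}
(Theorem~\ref{thm:RR}). For vector bundles this is the degree one case of
the problem left open in \cite{Gri}. We do not obtain the higher degrees.
Clausen's lectures \cite{Cl} describe a program with Scholze that approaches
Deligne cohomology by different methods. We make no use of it, and we
have not determined whether it also yields \eqref{eq:intro3}.

The proof replaces rational sections by a nowhere vanishing
\emph{smooth} section of $\bigoplus L_j$, which exists near a fiber for
dimensional reasons. We resolve the graph of $\pi$ by a Koszul complex,
so that all the analysis takes place on a fixed open subset of $X$ and
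never on a singular fiber. The smooth section deforms the resulting Dirac
operator to an invertible one, and parallel transport gives a frame of the
determinant. The Koszul complex has one more generator than the dimension
of $X$. This causes a cancellation which eliminates the curvature and the
torsion of $X$ in the semiclassical limit.

Several ingredients are borrowed. The connection on the determinant is
that of Quillen and Bismut--Freed \cite{BF,BGS}, with a compactly supported
cutoff in place of the heat kernel. Localization by a Koszul differential
is familiar from \cite{BL}, and the factorization through the graph is also
used in \cite{BSW}. The limit is computed with a variant of Getzler's
filtration \cite{BGV} and is a Mathai--Quillen form \cite{MQ}. The passage
from \eqref{eq:intro1} to \eqref{eq:intro3} adapts an idea of Nori
\cite{Nori}, in the form given to it by R\"ossler \cite{Ros} for smooth
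projective morphisms.

\subsection{Organization of the paper}

Section~\ref{sec:cup} describes the cup product, its fiber integral and
the Liouville functional. Section~\ref{sec:det} contains the facts we need
on determinant lines and Koszul complexes. The comparison is carried out
in Section~\ref{sec:comp}. Singular spaces and the Riemann--Roch formula
are treated in Section~\ref{sec:RR}, and Section~\ref{sec:concl} lists
what remains open. The semiclassical expansion is proved in the appendix.

\subsection{Notation and conventions}

Unless otherwise stated, $\pi\colon X\to S$ is a proper holomorphic map of
connected complex manifolds. We put $N=\dim X$, $m=\dim S$, $n=N-m$ and
$X_s=\pi^{-1}(s)$. For a coherent sheaf $\cG$, the complex $R\pi_*\cG$ is
perfect by Grauert's theorem, and $\lambda(\cG)$ denotes its determinant
\cite{KM}. Its class is additive in $\cG$. We write $\Pic(S)$ additively.

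If $\pi$ is onto, $S^\circ$ is the set of regular values, and
$S'\supset S^\circ$ is the set of points with $\dim X_s=n$. Both have
analytic complements. The complement of $S'$ has codimension at least two,
because $X$ is irreducible. By Hartogs' theorem, removing an analytic
subset of codimension at least two is injective on $\Pic(S)$.

A metric $\rho$ on a line bundle is the square of the norm, and
$c_1(\rho)=\frac{i}{2\pi}\delb\partial\log\rho$. We divide by the Tate
twists, so that Chern forms are real. Brackets and tensor products are
graded. We fix a real function $f\in C_c^\infty(-1,1)$ with $f(0)=1$, and
denote by $f_k$ its $k$-fold primitive vanishing on $[1,\infty)$.

\section{Cup products and the Liouville functional}\label{sec:cup}

\subsection{Deligne complexes}

We use the description of Deligne cohomology by currents \cite{Gil}. A
cochain of degree $k$ and weight $p$ is a triple $(Z,\omega,a)$. Here $Z$
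is a locally integral current of degree $k$, $\omega$ is a current of
degree $k$ in the Hodge filtration $F^p$, and $a$ is a current of degree
$k-1$. The differential is
\[
 \delta(Z,\omega,a)=(dZ,\,d\omega,\,\omega-Z-da).
\]
The cohomology is $H^k_\cD(X,\ZZ(p))$, and $\int_\pi$ is induced by the
direct image $\pi_*$ of currents. For a cocycle of degree and weight one,
$a$ is locally the sum of a holomorphic function and an integer valued
function. Thus $\exp(-2\pi ia)$ is an invertible holomorphic function.

The hermitian-holomorphic classes of degree $2p$ and weight $p$ are the
differential characters with curvature of type $(p,p)$ \cite{Bry}. They
are represented by cocycles with $a$ real and $\omega$ a smooth real
$(p,p)$-form \cite{HLZ}. Passing to the underlying Deligne class respects
products.

\subsection{Thom forms and the cup product}

Let $E$ be a hermitian bundle of rank $r$ with a unitary connection, and
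let $v$ be a smooth section. On $\Lambda E^*$ put $V=\iota_v+\iota_v^*$,
so that $V^2=|v|^2$. Let $\cR$ be the curvature of $\Lambda E^*$. Define
\begin{equation}\label{eq:thom}
 \Theta(E,v)=\Bigl(\frac{i}{2\pi}\Bigr)^r
 \Bigl[\Str f_r\bigl(|v|^2+\nabla V+\cR\bigr)\Bigr]^{(2r)},
\end{equation}
where $f_r$ is expanded in its Taylor series at $|v|^2$, and the
superscript selects the forms of degree $2r$. Only $f$ and its
derivatives occur. This is the Thom form of \cite{MQ}, with $f$ in place
of the Gaussian. It is real and closed, it vanishes where $|v|\ge1$, and
for $v=0$ it is the top Chern form.

The algebra $\operatorname{End}\Lambda E^*$ is a Clifford algebra on $2r$
generators, and the supertrace kills products of fewer than $2r$ of them.
The term $\nabla V$ is linear in the generators and $\cR$ is at most
quadratic. Hence in \eqref{eq:thom} each generator is used once, and is
accompanied by exactly one form degree. In particular, let $w$ be the
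tautological section of the trivial bundle $\CC^m$ over $\CC^m$. The factor
$\CC^m$ then contributes $(-1/\pi)^m$ times the volume form, and $2m$
derivatives of $f_r$. Integration in polar coordinates gives
\begin{equation}\label{eq:thomint}
 \int_{w\in\CC^m}\Theta\bigl(F\oplus\CC^m,(\sigma,w)\bigr)=\Theta(F,\sigma).
\end{equation}

Now let $(L_j,\rho_j)$, $0\le j\le n$, be hermitian holomorphic line
bundles on $X$. Put $F=\bigoplus L_j$, with its Chern connection, and
$\omega_F=c_1(\rho_0)\wedge\dots\wedge c_1(\rho_n)$. For a smooth section
$\sigma$ set
\[
 \psi_\sigma=-\int_0^\infty\iota_{\partial_\tau}\Theta(F,\tau\sigma)\,d\tau .
\]
This is the pullback of a global angular form. If $\sigma$ is transverse
to the zero section, with zero cycle $Z_\sigma$, then $\psi_\sigma$ is
locally integrable and $d\psi_\sigma=\omega_F-Z_\sigma$. The cocycle
\begin{equation}\label{eq:euler}
 (Z_\sigma,\omega_F,\psi_\sigma)
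\end{equation}
represents the Euler character of $F$ \cite{CS,HLZ}. The Euler character
is multiplicative under direct sums, and for a line bundle it is the first
Chern character \cite{CS}. Therefore \eqref{eq:euler} represents the
hermitian-holomorphic cup product
$[L_0,\rho_0]\cup\dots\cup[L_n,\rho_n]$.

\subsection{The Liouville functional}

Assume that $\pi$ is onto.

\begin{definition}
A \emph{trivialization} over an open set $U\subset S'$ is a pair
$b=(\sigma,\alpha)$ on $\pi^{-1}U$. Here $\sigma$ is a smooth section of
$F$ with $|\sigma|=2$, and $\alpha$ is a smooth $2n$-form with
$\psi_\sigma-d\alpha\in F^{n+1}$. Its \emph{Liouville action} is
\[
 \cS_b(s)=-4\pi\im\int_{X_s}\alpha,\qquad s\in U .
\]
\end{definition}

The fibers are counted with multiplicities. For an equidimensional proper
map of manifolds, the fiber integral of a smooth $2n$-form is a continuous
function, and it represents the direct image \cite{King}. So $\cS_b$ is
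continuous. Comparing types in $d\psi_\sigma=\omega_F$ gives
\begin{equation}\label{eq:lagr}
 \tfrac{i}{2\pi}\delb\partial\bigl(-4\pi\im\alpha^{n,n}\bigr)=\omega_F .
\end{equation}
Thus $-4\pi\im\alpha^{n,n}$ is a global substitute for the local
Lagrangian $\log\rho_0\,c_1(\rho_1)\cdots c_1(\rho_n)$.

Let $b=(\sigma,\alpha)$ and $b'=(\sigma',\alpha')$ be two trivializations
near $s\in S^\circ$. Since $F$ has real rank $2n+2$, there is a homotopy
$\tilde\sigma$ from $\sigma$ to $\sigma'$ with no zeros on
$[0,1]\times X_s$. Put
\begin{equation}\label{eq:g}
 g_{bb'}(s)=\exp 2\pi i\Bigl(\int_{X_s}(\alpha'-\alpha)
 -\int_{[0,1]\times X_s}\psi_{\tilde\sigma}\Bigr).
\end{equation}
By Stokes' theorem, another homotopy changes the last integral by an
intersection number, so $g_{bb'}$ is well defined.

\begin{lemma}\label{lem:cocycle}
Trivializations exist near every point of $S'$. The $g_{bb'}$ extend to
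invertible holomorphic functions. The line bundle on $S'$ with frames
satisfying $\be_{b'}=g_{bb'}\be_b$ has class
$\int_\pi c_1(L_0)\cup\dots\cup c_1(L_n)$.
\end{lemma}

\begin{proof}
For $s\in S'$ the fiber has real dimension $2n$, so a generic section of
$F$ has no zeros on it, nor on nearby fibers. This gives $\sigma$. The form
$\psi_\sigma$ is closed modulo $F^{n+1}$, so it defines a germ of
$R^{2n+1}\pi_*\Omega_X^{\le n}$ at $s$. This stalk vanishes, because
$R^q\pi_*$ of a coherent sheaf vanishes at $s$ for $q>\dim X_s$. This
gives $\alpha$.

Let $c$ be the cocycle \eqref{eq:euler} of a global transverse section
$\sigma_0$. Over $\pi^{-1}U$ choose a transverse homotopy from $\sigma_0$
to $\sigma$. Let $\theta$ and $W$ be the integrals along $[0,1]$ of its
angular form and of its zero cycle. Then
$\psi_\sigma-\psi_{\sigma_0}=d\theta-W$, whence
\[
 c=\delta\mathbf b,\qquad
 \mathbf b=(-W,\ \psi_\sigma-d\alpha,\ \theta-\alpha).
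\]
So $\pi_*c$ is represented by the \v{C}ech cocycle
$\pi_*(\mathbf b'-\mathbf b)$, that is, by the invertible holomorphic
functions $\exp\bigl(-2\pi i\,\pi_*(\theta'-\theta-\alpha'+\alpha)\bigr)$.
The sign is fixed by the case $\pi=\mathrm{id}$, in which
$e^{2\pi i\alpha}\sigma$ is a holomorphic frame of $L_0$. Concatenating the
two homotopies shows that these functions agree with \eqref{eq:g} almost
everywhere, hence on $S^\circ$ by continuity.
\end{proof}

We have $\cS_{b'}-\cS_b=\log|g_{bb'}|^2$. The Liouville actions therefore
define a continuous metric on this line bundle. For a submersion, the
resulting hermitian line bundle is the fiber integral of the
hermitian-holomorphic cup product.

\begin{remark}
The choice of $b$ corresponds to the choice of dilogarithms in the proof
of \cite[Theorem 5.1]{Ald1}, and it cannot be dispensed with. On a single
curve the hermitian-holomorphic group of degree four and weight two
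vanishes, since $H^3_\cD(X,\ZZ(2))\to H^3_\cD(X,\RR(2))$ is onto. We
therefore read that theorem as a statement on trivialized cocycles. The
invariant object is a hermitian line, and the action is the logarithm of
the norm of a vector in it.
\end{remark}

\section{Determinant lines and Koszul complexes}\label{sec:det}

\subsection{Determinant lines}\label{sec:lines}

All complexes in this subsection have Euler characteristic zero. For a
finite dimensional complex $K$, with even and odd parts $K^\pm$, put
$\det K=\det K^+\otimes(\det K^-)^{-1}$. If $K$ is acyclic, we trivialize
this line by $\det(d+\eta\colon K^+\to K^-)^{-1}$, where $\eta$ is a
contraction with $\eta^2=0$. We pair $\det K[1]$ with $\det K$ by
$(-1)^{\dim K^+}$ times the evident pairing. With this rule the
trivializations of $K$ and $K[1]$ are inverse to each other, and the cone
of the identity has trivialization $1$. These conventions differ from
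those of \cite{KM} by signs depending only on the ranks of the terms.
Such signs do not affect the isomorphism class of a determinant bundle.

Let $\cH=\cH^+\oplus\cH^-$ be a Hilbert bundle over a manifold $T$, with a
unitary connection $\nabla$ of curvature $\cR$. Let $D$ be a smooth family
of odd self-adjoint operators of index zero, with constant domain in local
trivializations. Assume that the spectral subspace of $D^2$ for $[0,2]$ is
finite dimensional. For $1<a<2$, the spectral subspaces $K$ for $[0,a]$
form a vector bundle over the set where $a$ is not an eigenvalue. Let
$\Pi$ be the orthogonal projection on $K$, and let $\nabla^K$ be the
connection on $\det K$ induced by $\Pi\nabla$. We equip $\det K$ with the
unitary connection
\begin{equation}\label{eq:conn}
 \nabla^K+\tfrac12\Str_K\bigl(g(D^2)D\,\nabla D\bigr),
 \qquad g(x)=\frac{1-f(x)}{x}.
\end{equation}
If $D$ is invertible, let $\bt$ be the unit vector in the direction of
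$\det(D\colon K^+\to K^-)^{-1}$. It satisfies
$\nabla^K\bt=-\frac12\Str_K(D^{-1}\nabla D)\,\bt$, so it is parallel for
\eqref{eq:conn} when $D^2\ge1$. We apply this to the spectral subspaces
for $(a,a']$ in order to glue the bundles $\det K$. The result is a
hermitian line bundle $\det D$ with a unitary connection, which has the
parallel unit section $\bt$ wherever $D^2\ge1$.

Write $f'(D^2;Y)=\frac{d}{d\nu}\big|_{\nu=0}f(D^2+\nu Y)$.

\begin{lemma}\label{lem:curv}
On two coordinate vector fields of $T$, the curvature of $\det D$ is
\begin{equation}\label{eq:curv}
 \Omega_{12}=\Str\bigl(f(D^2)\cR_{12}\bigr)
 -\Str\bigl(f'(D^2;\nabla_1D)\,\nabla_2D\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\cH=K$, and differentiate \eqref{eq:conn}. Since
$[\nabla_1,\nabla_2]D=[\cR_{12},D]$, the terms containing $\cR$ add up to
$\Str\cR_{12}-\Str((1-f(D^2))\cR_{12})$. Put $Y_j=\nabla_jD$ and
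$\phi(\mu)=\mu g(\mu^2)$. Let $\epsilon$ be the grading operator, which
reverses the sign of the eigenvalues $\mu$ of $D$. In an eigenbasis the
remaining terms are
\[
 \frac12\sum_{\mu,\mu'}\Bigl(\frac{\phi(\mu)-\phi(\mu')}{\mu-\mu'}
 +\frac{\phi(\mu)+\phi(\mu')}{\mu+\mu'}\Bigr)
 (Y_1)_{\mu\mu'}(Y_2\epsilon)_{\mu'\mu}
 =-\sum_{\mu,\mu'}\frac{f(\mu^2)-f(\mu'^2)}{\mu^2-\mu'^2}
 (Y_1)_{\mu\mu'}(Y_2\epsilon)_{\mu'\mu}.
\]
This is the second term of \eqref{eq:curv}. In general the curvature of
$K$ has the additional term $\Pi[\nabla_1\Pi,\nabla_2\Pi]\Pi$. For $\mu$ in
$K$ and $\mu'$ outside $K$ we have
$(\nabla_j\Pi)_{\mu\mu'}=(Y_j)_{\mu\mu'}/(\mu-\mu')$. Inserted in
$\Str(f(D^2)\,\cdot\,)$, the additional term gives precisely the part of
the last sum in which one spectral parameter lies outside $K$. That part
is to be read as a spectral integral.
\end{proof}

Suppose now that $T$ is complex, that $\cH$ is a holomorphic bundle with
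its Chern connection and a finite $\ZZ$-grading $\mathsf N$, and that
$D=d+d^*$. Here $d$ is a differential which, in local holomorphic
trivializations, is a fixed closed operator plus a bounded holomorphic
perturbation. The perturbation lemma, applied to the Hodge decomposition
at one point, gives locally a finite dimensional holomorphic complex $W$
and a holomorphic homotopy equivalence $j\colon W\to\cH$. The lines
$\det W$ glue to a holomorphic line bundle $\det(\cH,d)$.

Let $G$ be the primitive of $g$ equal to $\log x$ on $[1,\infty)$, and put
$\gamma=\Str_K\bigl(\mathsf N\,G(D^2)\bigr)$. Identify $\det(\cH,d)$ with
$\det K$ by means of $\Pi j$, and define the \emph{spectral metric}
\begin{equation}\label{eq:specmetric}
 \|\cdot\|^2=e^{-\gamma}\,|\cdot|^2_{\det K}.
\end{equation}

\begin{lemma}\label{lem:chern}
The metric \eqref{eq:specmetric} is independent of $a$. Multiplication by
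$e^{\gamma/2}$ defines an isometry $\det D\to\det(\cH,d)$ which carries
\eqref{eq:conn} to the Chern connection. Where $D^2\ge1$, it carries $\bt$
to the trivialization of the acyclic complex.
\end{lemma}

\begin{proof}
On an acyclic spectral subcomplex take $\eta=d^*D^{-2}$. The operators
$d+\eta$ and $D$ differ by a positive factor, so the trivialization of the
complex is $\exp\bigl(\frac12\Str\mathsf N\log D^2\bigr)\bt$. This proves
the first and last assertions, and the compatibility with gluing.

Next, $\nabla^{0,1}\Pi$ commutes with $d$, and
$\Pi(\nabla^{0,1}\Pi)=\Pi(\nabla^{0,1}\Pi)(1-\Pi)$ factors through the
contractible complex $K^\perp$. So the $(0,1)$-derivative of $\Pi j$ is
null-homotopic. On the cone of $\Pi j$, the $(0,1)$-derivative of the
differential is then $[d,k]$ with $k$ strictly triangular. The logarithmic
derivative of the trivialization of the cone is
$\pm\Str(\eta[d,k])=\pm\Str k=0$. Hence $\nabla^K$ is the Chern connection
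of $|\cdot|_{\det K}$; compare \cite{BGS}.

Finally, $\nabla^{1,0}d^*=0$ and $d^*\mathsf N=(\mathsf N+1)d^*$ give
\[
 \partial\gamma=\Str_K\bigl(\mathsf N g(D^2)[\nabla^{1,0}d,d^*]\bigr)
 =-\Str_K\bigl(g(D^2)\,d^*\nabla^{1,0}d\bigr).
\]
The imaginary one-form in \eqref{eq:conn} therefore equals
$\frac12(\delb\gamma-\partial\gamma)$. The Chern connection
$\nabla^K-\partial\gamma$, conjugated by $e^{\gamma/2}$, is $\nabla^K$ plus
the same form.
\end{proof}

\subsection{Koszul complexes and the semiclassical limit}\label{sec:koszul}

Fix a hermitian metric on $X$. Let $M\subset X$ be open and relatively
compact. No regularity of its boundary is needed. Let $E$ be a hermitian
bundle of rank $r>N$ on a neighborhood of $\overline M\times T$, with a
unitary connection that restricts on each slice to the Chern connection
of a holomorphic structure. Let $v$ be a smooth section with $|v|\ge2$
outside $M_0\times T$, where $M_0\subset M$ is compact.

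The spaces $\cH=L^2(M,\Lambda^{0,\bullet}\otimes\Lambda E^*)$ form a
Hilbert bundle on $T$, with the connection induced by that of $E$. Let
$\delb$ be the maximal closed extension, and $\delb^*$ its Hilbert space
adjoint. We normalize the norms of forms so that the square of the
self-adjoint operator $D_0=\delb+\delb^*$ has principal symbol $|\xi|^2$.
For $h>0$ put
\[
 D=hD_0+V .
\]
The operator $V$ preserves the domain of $\delb$. Being self-adjoint, it
also preserves that of $\delb^*$, and $[D_0,V]$ is bounded. Thus, locally
uniformly on $T$,
\begin{equation}\label{eq:est}
 \|Du\|^2\ge\tfrac12\|hD_0u\|^2+\bigl\||v|u\bigr\|^2-Ch\|u\|^2 .
\end{equation}
In our applications $v$ deforms to a section with $|v|\ge2$ everywhere, so
the index is zero. We assume this from now on.

\begin{proposition}\label{prop:limit}
For small $h$ the hypotheses of Section~\ref{sec:lines} hold. As $h\to0$,
locally uniformly on $T$:
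\begin{enumerate}
\item[(i)] $\frac{i}{2\pi}\Omega=\int_M\Theta(E,v)+O(h)$ if $r=N+1$, and
$\Omega=O(h)$ if $r>N+1$;
\item[(ii)] $\Str\bigl(f'(D^2;\nabla_1D)\,Y\bigr)=O(h)$ for $Y=h\delb$ and
for $Y=h\delb^*$.
\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{sec:app}.

\subsection{The graph}\label{sec:graph}

Let $B$ be a relatively compact open subset of a chart $z$ of $S$, and
let $U\Subset B$. Put
\[
 M=\pi^{-1}B,\qquad E=F\oplus\CC^m,\qquad w(x,s)=z(\pi(x))-z(s)
 \quad (x\in M,\ s\in U).
\]
The rank of $E$ is $N+1$. Give $\CC^m$ the norm $\eps^{-1}|\cdot|$. For
small $\eps$, the norm of $w$ is at least $2$ outside a compact set
$M_0\subset M$. Place $\Lambda^jE^*$ in degree $-j$, and consider the
differential $\delb+\iota_w$ on $\cH$. We multiply the norm of
$(0,q)$-forms by $h^q$. Up to unitary equivalence, this replaces the
differential by $d=h\delb+\iota_w$. From now on
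\[
 \lambda=\lambda\Bigl(\sum_j(-1)^j\Lambda^jF^*\Bigr)
 =\lambda\Bigl(\prod_{j=0}^n(1-L_j^{-1})\Bigr).
\]

\begin{lemma}\label{lem:graph}
There is a natural holomorphic isomorphism $\det(\cH,d)\cong\lambda|_U$,
compatible with shrinking $B$ and with changes of chart.
\end{lemma}

\begin{proof}
Fix $s_0\in U$. For $s$ near $s_0$, on $M\setminus M_0$, put
$\eta_0=\iota^*_{w(\cdot,s_0)}/\langle w(\cdot,s),w(\cdot,s_0)\rangle$.
Then $[d,\eta_0]=1+h[\delb,\eta_0]$, and the last term is a nilpotent
bundle map commuting with $d$. So $\eta=\eta_0(1+h[\delb,\eta_0])^{-1}$ is
a bundle map, holomorphic in $s$, with $[d,\eta]=1$. If
$\chi\in C_c^\infty(M)$ equals $1$ near $M_0$, then
\begin{equation}\label{eq:J}
 J=1-[d,(1-\chi)\eta]=\chi+h\,\delb\chi\wedge\eta
\end{equation}
is a compactly supported chain map homotopic to the identity. Hence
holomorphic sections of $(\cH,d)$ are homotopy equivalent to those with
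compact support along $M$. By the Dolbeault lemma for locally square
integrable forms, the latter compute the direct image with proper supports
of the Koszul complex $(\Lambda E^*,\iota_w)$ on $M\times U$. This Koszul
complex resolves the graded sheaf $\Lambda F^*$ carried by the graph of
$\pi$, which proves the first assertion.

Shrinking $B$ corresponds to restriction of forms. For another chart we
have $w'=\kappa w$ near the graph, with $\kappa$ an invertible holomorphic
matrix pulled back from $S\times S$. The induced isomorphism of Koszul
resolutions is the identity on the graph.
\end{proof}

We denote by $\|\cdot\|_{h,\eps}$ the resulting spectral metric on
$\lambda|_U$.

\section{Cup products and the determinant of cohomology}\label{sec:comp}

\subsection{Construction of local frames}

Assume that $\pi$ is onto, and keep the notation of
Section~\ref{sec:graph}. Let $\sigma$ be a smooth section of $F$ near
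$\overline M$ with $|\sigma|=2$. Apply Section~\ref{sec:koszul} to
\[
 v=(\tau\sigma,w),\qquad 0\le\tau\le1 .
\]
At $\tau=1$ we have $D^2\ge1$ by \eqref{eq:est}. Transport the section
$\bt$ along $\tau$ to $\tau=0$. By Lemmas~\ref{lem:chern} and
\ref{lem:graph} we obtain a smooth frame $\ell_{h,\eps}(\sigma)$ of
$\lambda|_U$, of norm one for $\|\cdot\|_{h,\eps}$. Since $\bt$ is parallel
at $\tau=1$,
\begin{equation}\label{eq:beta}
 \nabla\ell_{h,\eps}=\beta\,\ell_{h,\eps},\qquad
 \beta=-\int_0^1\iota_{\partial_\tau}\Omega\,d\tau .
\end{equation}
Write $\ell_{h,\eps}=e^{\varphi}\be$, with $\be$ a local holomorphic frame.
Then $\delb\varphi=\beta^{0,1}$.

The same identity controls the dependence on the metrics. Suppose they
depend on a real parameter $t$. Introduce a complex parameter $\zeta$ with
$\re\zeta=t$, keeping the holomorphic data constant in $\zeta$, and apply
the construction over the enlarged base. The function $\varphi$ does not
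depend on $\im\zeta$, so
\begin{equation}\label{eq:param}
 \partial_t\varphi=2\beta(\partial_{\bar\zeta}).
\end{equation}

\begin{lemma}\label{lem:h}
The limit $\ell_\eps(\sigma)=\lim_{h\to0}\ell_{h,\eps}(\sigma)$ exists
locally uniformly and is a continuous frame. The identities
$\delb\varphi=\beta^{0,1}$ and \eqref{eq:param} hold for it as
distributions, with $\beta$ replaced by
\[
 \beta_\eps=2\pi i\int_0^1\Bigl(\int_M\iota_{\partial_\tau}\Theta(E,v)\Bigr)d\tau .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:param} with $h=e^t$. In the unitary trivialization, the
Chern connection in the variable $\zeta$ is the flat connection with form
$i\mathsf q\,d(\im\zeta)$, where $\mathsf q$ is the degree of forms on $M$.
The two covariant derivatives of $D$ are $h(\delb+\delb^*)$ and
$ih(\delb-\delb^*)$. By \eqref{eq:curv} and
Proposition~\ref{prop:limit}(ii), we get $h\,\partial_h\varphi=O(h)$. Thus
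$\varphi$ converges. Part (i) of the proposition gives $\beta\to\beta_\eps$.
\end{proof}

\begin{lemma}\label{lem:domain}
Fix $s$ and $\eps$. The vector $\ell_\eps(\sigma)(s)$ is unchanged if $B$
is replaced by a smaller open set $B'$ with $M_0\subset M'=\pi^{-1}B'$.
\end{lemma}

\begin{proof}
Let $\cH'$ and $D'$ be the objects attached to $M'$. Choose $\chi$ in
\eqref{eq:J} with support in $M'$. Then $J\colon\cH'\to\cH$ is a homotopy
inverse to restriction. For $\kappa\in\CC$ with $|\kappa|\le2$, consider
on $\cH\oplus\cH'[1]$ the operator
\[
 D_\kappa=\begin{pmatrix}D&\kappa J\\ \bar\kappa J^*&-D'\end{pmatrix},
\]
which also depends on $\tau$. At $\tau=0$ it comes from the cone of
$\kappa J$, a holomorphic family of complexes. The determinant of this
family is $\lambda_s\otimes\lambda_s^{-1}=\CC$. For $\kappa\neq0$ the cone
is acyclic, and its trivialization is $1$, because the Euler
characteristic vanishes.

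Since $J=\chi+O(h)$ and $[D,\chi]=O(h)$, the estimate \eqref{eq:est} holds
for $D_\kappa$ with $|v|^2+|\kappa|^2\chi^2$ in place of $|v|^2$, and with
the same error $Ch\|u\|^2$. Near $M_0$, the operator $D_\kappa$ is that of
Section~\ref{sec:koszul} for the section $(v,\kappa)$ of $E\oplus\CC$,
which has rank $N+2$. The proof of Proposition~\ref{prop:limit} uses only
this estimate, the identity $[D_\kappa,\chi_1]=h[D_0,\chi_1]$ for functions
$\chi_1$, and the form of the operator near $M_0$. Hence the curvature of
$\det D_\kappa$ is $O(h)$.

Transporting $\bt$ from $\tau=1$ to $\tau=0$ now gives a function
$e^{\varphi(\kappa)}$ with $\delb\varphi=O(h)$. Its value at $\kappa=0$ is
the ratio of the frames $\ell_{h,\eps}$ defined by $M$ and by $M'$. For
$|\kappa|=2$ we have $D_\kappa^2\ge1$ for all $\tau$, so $e^\varphi=1$ by
Lemma~\ref{lem:chern}. We may take $\varphi=0$ on this circle. The
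Cauchy--Pompeiu formula gives $\varphi(0)=O(h)$.
\end{proof}

\begin{lemma}\label{lem:eps}
The limit $\ell(\sigma)=\lim_{\eps\to0}\ell_\eps(\sigma)$ exists locally
uniformly on $U\cap S^\circ$ and is a frame there. It depends neither on
$B$ nor on the chart.
\end{lemma}

\begin{proof}
Fix a regular value $s$. Let the metric on $\CC^m$ be $\eps^{-2}H_t$, where
$H_t$ is a family of hermitian matrices depending smoothly on $t$ and on
the point of $M$. We estimate $\beta_\eps(\partial_{\bar\zeta})$.

In \eqref{eq:thom}, the factors belonging to $\CC^m$ have total form
degree $2m$, and $d\bar\zeta$ can come only from one of them. On the
support of $\Theta$, the derivative of $w$ has norm $O(\eps^{-1})$ along
$M$ and $O(1)$ along $\zeta$. The curvature of $H_t$ is $O(1)$. The
integrand is therefore $O(\eps^{1-2m})$. Its support has volume
$O(\eps^{2m})$, since $s$ is regular. By \eqref{eq:param},
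$\partial_t\varphi=O(\eps)$, locally uniformly on $S^\circ$.

Taking $H_t=e^{-2t}$ gives $\eps\,\partial_\eps\varphi=O(\eps)$, so the
limit exists. It is independent of $B$ by Lemma~\ref{lem:domain}. After
shrinking $B$, a change of chart $w'=\kappa w$ amounts to using the metric
$\kappa^*\kappa$ on $\CC^m$. Taking $H_t=(1-t)+t\kappa^*\kappa$ shows that
this changes $\varphi$ by $O(\eps)$.
\end{proof}

\subsection{The comparison}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\pi\colon X\to S$ be a proper holomorphic map of connected complex
manifolds, with $n=\dim X-\dim S\ge0$. Let $(L_j,\rho_j)$, $0\le j\le n$,
be holomorphic line bundles with smooth hermitian metrics, and let
$\lambda=\det R\pi_*\prod_j(1-L_j^{-1})$.
\begin{enumerate}
\item[(a)] In $\Pic(S)$ we have
$\lambda=\int_\pi c_1(L_0)\cup\dots\cup c_1(L_n)$.
\item[(b)] Suppose that $\pi$ is onto. Over $S^\circ$ the limit
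$\|\cdot\|=\lim_{\eps\to0}\lim_{h\to0}\|\cdot\|_{h,\eps}$ exists, and it
extends to a continuous metric on $\lambda|_{S'}$. Each trivialization $b$
determines a holomorphic frame $\be_b$ of $\lambda$, and
\[
 \be_{b'}=g_{bb'}\,\be_b,\qquad \log\|\be_b\|^2=\cS_b .
\]
\end{enumerate}
In particular, for a submersion, $(\lambda,\|\cdot\|)$ is the fiber
integral of $[L_0,\rho_0]\cup\dots\cup[L_n,\rho_n]$ in
hermitian-holomorphic Deligne cohomology.
\end{theorem}

\begin{proof}
We first prove (b). For $b=(\sigma,\alpha)$, define over the regular values
\[
 \be_b=\exp(2\pi i\,\pi_*\alpha)\,\ell(\sigma).
\]
We must show that $\be_b$ extends to a holomorphic frame. This is a local
question. By \eqref{eq:thomint} and the substitution $w\mapsto\eps w$,
\begin{equation}\label{eq:delta}
 \Theta\bigl(E,(\tau\sigma,w)\bigr)\longrightarrow
 \Theta(F,\tau\sigma)\wedge[w=0]\qquad(\eps\to0)
\end{equation}
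as currents, provided that $w$ is a submersion along its zero set. This is
so on $M\times\{s\}$ when $s$ is regular. It is \emph{always} so on
$M\times U$, because $\partial w/\partial z(s)=-1$. Consequently
$\beta_\eps\to-2\pi i\,\pi_*\psi_\sigma$ as currents on all of $U$. Since
$\psi_\sigma-d\alpha\in F^{n+1}$, we obtain
\[
 \beta_\eps^{0,1}\longrightarrow-2\pi i\,\delb\,\pi_*\alpha .
\]

Take $U$ to be a polydisc, and write $\ell_\eps(\sigma)=e^{\varphi_\eps}\be$
with $\varphi_\eps$ continuous in $(s,\eps)$. On a smaller polydisc, the
proof of the Dolbeault--Grothendieck lemma provides a continuous operator
$I$ on currents which solves $\delb I\gamma=\gamma$ for $\delb$-closed
$(0,1)$-currents $\gamma$. The functions
$\varphi_\eps-I\beta_\eps^{0,1}$ are holomorphic. By Lemma~\ref{lem:eps}
they converge on $S^\circ$ as distributions, hence locally uniformly. They
then converge on the whole smaller polydisc, by the maximum principle on
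small discs whose boundaries lie in $S^\circ$. Thus $\varphi_\eps$
converges to a distribution $\varphi$, and $\varphi+2\pi i\,\pi_*\alpha$ is
holomorphic. So $\be_b=\exp(\varphi+2\pi i\,\pi_*\alpha)\,\be$ is a
holomorphic frame, also at the critical values.

Since $\ell_{h,\eps}$ has norm one, the spectral metrics converge on
$S^\circ$ to the metric with $\|\ell(\sigma)\|=1$. Hence
$\log\|\be_b\|^2=\cS_b$, and the continuity of $\cS_b$ gives the extension
to $S'$.

To compare two frames, fix $s\in S^\circ$. Join $\sigma$ to $\sigma'$ near
$X_s$ by a homotopy $\tilde\sigma$ of norm $2$, and use its parameter as a
coordinate on $T$. At $\tau=0$ the operator $D$ does not depend on this
coordinate. From \eqref{eq:beta}, Proposition~\ref{prop:limit} and
\eqref{eq:delta} we get
\[
 \ell(\sigma')=\exp\Bigl(-2\pi i\int_{[0,1]\times X_s}\psi_{\tilde\sigma}\Bigr)\,\ell(\sigma).
\]
Thus $\be_{b'}=g_{bb'}\be_b$ on $S^\circ$, and so everywhere. This proves
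(b).

If $\pi$ is onto, (b) and Lemma~\ref{lem:cocycle} give (a) over $S'$, hence
over $S$. If $\pi$ is not onto, its image $Z$ is an irreducible analytic
set, and both sides of (a) are trivial off $Z$. We may assume that $Z$ is
a divisor. After removing a subset of codimension two, $Z$ is smooth and
$X\to Z$ is a submersion, with fibers $X_z$ of dimension $n+1$. The left
side is $k[Z]$, where $k$ is the Euler characteristic of
$\prod(1-L_j^{-1})$ on $X_z$. Factoring $\pi$ through $Z$ shows that the
right side is $k'[Z]$, with $k'=\int_{X_z}\omega_F$. The
Hirzebruch--Riemann--Roch theorem for compact complex manifolds, due to
Atiyah and Singer, gives $k=k'$.
\end{proof}

\subsection{The variational problem}

\begin{corollary}\label{cor:var}
Suppose that $\pi$ is onto, and let $\be$ be a local holomorphic frame of
$\lambda$ over $S'$. Then
\[
 \tfrac{i}{2\pi}\delb\partial\log\|\be\|^2
 =\pi_*\bigl(c_1(\rho_0)\wedge\dots\wedge c_1(\rho_n)\bigr)
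\]
as currents. If $\rho_0$ is replaced by $e^\phi\rho_0$, with $\phi$ smooth
and real, then $\log\|\be\|^2$ increases by
\begin{equation}\label{eq:var}
 \int_{X_s}\phi\;c_1(\rho_1)\wedge\dots\wedge c_1(\rho_n).
\end{equation}
\end{corollary}

\begin{proof}
The first formula follows from Theorem~\ref{thm:main} and \eqref{eq:lagr}.
For the second, by continuity we may fix $s\in S^\circ$. Use the metric
$e^{\chi(t)\phi}\rho_0$, where $t=\re\zeta$, $\chi(t)=0$ for $t\le0$, and
$\chi(1)=1$. At $\tau=0$ the form $\Omega$ is the curvature of the spectral
metric. By Proposition~\ref{prop:limit} and \eqref{eq:delta}, the function
$\partial_t^2\log\|\be\|_{h,\eps}^2$ converges, locally uniformly in $t$,
to $\chi''(t)$ times \eqref{eq:var}. Integrate twice from $t=0$.
\end{proof}

Let $X$ be a curve, $S$ a point, and $(L_0,\rho_0)=(L_1,\rho_1)=(TX,\rho)$.
Applying \eqref{eq:var} twice shows that the substitution
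$\rho\mapsto e^\phi\rho$ increases $\log\|\be\|^2$ by
\[
 \frac{i}{\pi}\int_X\bigl(\tfrac12\partial\phi\wedge\delb\phi
 +\phi\,\delb\partial\log\rho\bigr).
\]
Up to a normalizing factor, this is the change of the Liouville action
without area term \cite[Proposition 4.4]{Ald1}. The two functionals thus
agree up to normalization and an additive constant.

In any dimension, a volume form $\mu$ on a compact $X$ defines a metric
$\rho=\mu^{-1}$ on $K_X$. Taking all the $(L_j,\rho_j)$ equal to
$(K_X,\rho)$, the functional $\frac1{n+1}\log\|\be\|^2+\int_X\mu$ has the
Euler--Lagrange equation $c_1(\rho)^n=\mu$. For $n=1$ this is the Liouville
equation, up to scale.

\section{Singular spaces and the Riemann--Roch formula}\label{sec:RR}

\subsection{Coherent sheaves on complex spaces}

By a \emph{product of length $k$} we mean a virtual bundle
$\prod_{j=1}^k(1-L_j^{-1})$. The identity
\[
 (1-a)(1-b)=(1-a)+(1-b)-(1-ab)
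\]
writes any product of length greater than $n+2$ as a combination of
products of length $n+2$. Together with Theorem~\ref{thm:main}(a) and the
additivity of $c_1$, it shows that $\lambda$ vanishes on the latter. We
obtain the following.

\begin{corollary}\label{cor:cube}
In the situation of Theorem~\ref{thm:main}, $\lambda$ vanishes on all
products of length at least $n+2$. In particular, every line bundle $L$
has a Knudsen--Mumford expansion
\[
 \lambda(L^k)=\sum_{j=0}^{n+1}\binom kj\,\lambda\bigl((L-1)^j\bigr),
 \qquad k\in\ZZ,
\]
whose leading coefficient is $\int_\pi c_1(L)^{n+1}$.
\end{corollary}

\begin{proposition}\label{prop:sing}
Let $\pi\colon Y\to S$ be a proper map from a complex space of dimension at
most $m+n$, where $n\ge0$. Let $\cG$ be coherent on $Y$, and let $P$ be a
product of length $k$.
\begin{enumerate}
\item[(a)] If $k\ge n+2$, then $\lambda(\cG\cdot P)=0$.
\item[(b)] Suppose that $k=n+1$, that $Y$ is reduced and irreducible of
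dimension $m+n$, and that $\pi$ is onto. Then
$\lambda(\cG\cdot P)=\rk\cG\int_{\tilde Y/S}c_1(L_1)\cup\dots\cup c_1(L_k)$
for a resolution of singularities $\tilde Y$ of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $Y$ is a connected manifold of dimension $m+n$ and that
$\cG$ is a vector bundle. Let $p$ be the projection of its flag bundle, of
relative dimension $d$. There is a product $P'$ of length $d$ with
$Rp_*P'=1$. Indeed, for a projective bundle with fiber $\PP^e$ one has
$Rp_*(1-\cO(-1))^e=1$, and we iterate this. For $k\ge n+1$, the class
$(p^*\cG-\rk\cG)\,P'\,p^*P$ is a combination of products of length at least
$n+d+2$. Corollary~\ref{cor:cube} gives
$\lambda(\cG\cdot P)=\rk\cG\cdot\lambda(P)$, and both assertions follow in
this case.

We use the following consequence of the theorems of Rossi \cite{Rossi} and
Hironaka. If $\cG$ is coherent on a reduced irreducible space, there is a
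proper modification $g$ from a manifold such that
$\mathcal V=g^*\cG/\text{torsion}$ is locally free. The map
$\cG\to g_*\mathcal V$ is generically an isomorphism, and the higher
direct images vanish generically. So $\cG-Rg_*\mathcal V$ is a finite
combination of sheaves with smaller support.

Now consider (a) when the support of $\cG$ does not map onto $S$. Then
$\lambda(\cG\cdot P)$ is a divisor. Its multiplicity along a prime divisor
$Z$ can be computed near a general point $z\in Z$. There, the powers of an
equation of $Z$ give a finite filtration of $\cG$, whose quotients are flat
over $Z$ by Frisch's generic flatness theorem. The multiplicity is
therefore a sum of Euler characteristics of classes $\cG'\cdot P$, with
$\cG'$ coherent on the compact space $Y_z$, and $\dim Y_z\le n+1<k$. These
vanish by the d\'evissage just recalled and the
Hirzebruch--Riemann--Roch theorem.

In general, only finitely many components of the support map onto $S$. We
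argue by induction on their largest dimension, and on the number of them
with this dimension. Let $Y_0$ be one of largest dimension, with ideal
$\mathcal I$. For large $j$, the support of $\mathcal I^j\cG$ does not
contain $Y_0$. We may therefore assume that $\cG$ is a sheaf on $Y_0$. By
d\'evissage and induction we may replace it by $Rg_*\mathcal V$, which is
the first case. This proves (a).

For (b), apply the d\'evissage once. The sheaves with smaller support
contribute nothing, by (a) if $n\ge1$, and by the argument just given for
supports not mapping onto $S$ if $n=0$. The first case then applies to
$\mathcal V$.
\end{proof}

\subsection{The Riemann--Roch formula in degree one}

\begin{theorem}\label{thm:RR}
Let $\pi\colon X\to S$ be a proper holomorphic map of connected complex
manifolds, with $n=\dim X-\dim S$. For every holomorphic vector bundle $E$
on $X$,
\[
 \det R\pi_*E=\int_\pi\bigl[\ch(E)\Td(TX-\pi^*TS)\bigr]_{n+1}
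 \qquad\text{in }\Pic(S)\otimes\QQ ,
\]
where the characteristic classes are taken in Deligne cohomology.
\end{theorem}

\begin{proof}
For a flag bundle $p$ we have $Rp_*\cO=\cO$ and $\int_p\Td(T_p)=1$. So
neither side changes when $X$ is replaced by a flag bundle over it, and
$T_p$ is a sum of line bundles in $K$-theory. We may therefore assume
that $n\ge1$, and that $E$, $TX$ and $\pi^*TS$ are sums of line bundles in
$K$-theory.

Introduce a variable for each of these line bundles, so that the bundle is
its exponential. Denote by $t_1,\dots,t_N$ the variables of $TX$ and by
$s_1,\dots,s_m$ those of $\pi^*TS$. Let $A$ be the ring of rational power
series in all the variables. By Corollary~\ref{cor:cube}, $\lambda$ induces
a linear map $A\to\Pic(S)\otimes\QQ$ which vanishes on series of order at
least $n+2$. By Theorem~\ref{thm:main}(a) it equals $\int_\pi$ in degree
$n+1$. Let $\Psi$ be the automorphism of $A$ that doubles the variables.
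We claim that
\begin{equation}\label{eq:adams}
 \lambda\bigl(\Psi(x)\,\vartheta^{-1}\bigr)=2\lambda(x),\qquad
 \vartheta=\frac{\prod_i(1+e^{-t_i})}{\prod_j(1+e^{-s_j})}.
\end{equation}
This implies the theorem. Indeed, the Todd series of $TX-\pi^*TS$ satisfies
$\Psi(\Td)=2^n\Td/\vartheta$. For $y$ homogeneous of degree $j$,
\eqref{eq:adams} gives $(2^{j-n}-2)\,\lambda(y/\Td)=0$. Hence
$\lambda(y/\Td)$ vanishes unless $j=n+1$, when it equals $\int_\pi y$.
Apply this to the components of $\ch(E)\Td$.

It suffices to prove \eqref{eq:adams} when $x$ is a line bundle $L$. We
follow Nori and R\"ossler \cite{Nori,Ros}. Let $W$ be the blow-up of the
diagonal of $X\times X$, with the involution exchanging the factors. Its
fixed locus is the exceptional divisor $P=\PP(TX)$, with projection
$p\colon P\to X$. Let $q\colon W\to S\times S$ be the natural map, let
$\Delta$ be the diagonal of $S\times S$, and put $Y=q^{-1}\Delta$. An
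equivariant coherent sheaf $\cG$ on $Y$ has invariant and anti-invariant
parts $\cG^\pm$ on the quotient of $Y$, which is proper over $S$. Put
\[
 \tr\cG=\lambda(\cG^+)-\lambda(\cG^-).
\]
The complex $\mathcal C=(L\boxtimes L)\otimes Lq^*\cO_\Delta$ is locally a
Koszul complex on equations of $Y$. Its cohomology sheaves are thus sheaves
on $Y$, and we define $\tr\mathcal C$ as the alternating sum of their
traces. We compute it in two ways.

First, put $C=R\pi_*L$. The K\"unneth and projection formulas give
$Rq_*\mathcal C=\Delta_*(C\otimes^LC)$, with the involution exchanging the
factors. The expression $\det(C\otimes^LC)^+-\det(C\otimes^LC)^-$ is
additive in $C$, since the cross terms cancel. It equals $2\det C$ for a
vector bundle, by the formulas for the determinants of $\mathrm{Sym}^2$ and
$\Lambda^2$. For a torsion sheaf both sides are divisors, and they agree by
the local computation for $\cO/(t)$, where $t$ is a coordinate. Off
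codimension two, every coherent sheaf is an extension of a vector bundle by
a torsion sheaf. Hence
\[
 \tr\mathcal C=2\lambda(L).
\]

Second, let $Q$ be $\cO(-P)$ twisted by the sign character. The involution
acts trivially on $Q|_P=\cO(1)$, so $Q$ descends to the quotient of $W$. By
Proposition~\ref{prop:sing}(a), $\tr(\mathcal C\cdot(1-Q)^k)=0$ for large
$k$. Put $y_k=\sum_{j<k}2^{-j-1}(1-Q)^j$, so that
$(1+Q)y_k=1-2^{-k}(1-Q)^k$. Twisting by the sign character reverses the
sign of $\tr$. Therefore
\[
 \tr\mathcal C=\tr\bigl(\mathcal C\,(1+Q)\,y_k\bigr)
 =\tr\bigl(\mathcal C\,(1-\cO(-P))\,y_k\bigr)
 =\tr\bigl(\mathcal C|_P\,y_k\bigr),
\]
where the restriction is derived. The cohomology of $\mathcal C|_P$ in
degree $-j$ is $p^*(L^2\otimes\pi^*\Omega_S^j)$, and the involution acts on
it by $(-1)^j$. It follows that
\[
 2\lambda(L)=\lambda\Bigl(L^2\prod_j(1+e^{-s_j})\cdot Rp_*y_k\Bigr).
\]
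Now $Rp_*\cO(j)=\mathrm{Sym}^j\Omega^1_X$ for $j\ge0$. With
$\omega_i=e^{-t_i}$, this gives for every polynomial $\phi$
\[
 Rp_*\phi(\cO(1))=\sum_i
 \frac{\phi(\omega_i)\,\omega_i^{N-1}}{\prod_{j\neq i}(\omega_i-\omega_j)} .
\]
This divided difference lowers the order of vanishing at $1$ by at most
$N-1$. As $k\to\infty$, the element $Rp_*y_k$ therefore converges in $A$ to
the value of the right side for $\phi(\omega)=(1+\omega)^{-1}$. By partial
fractions this value is $\prod_i(1+\omega_i)^{-1}$, which proves
\eqref{eq:adams}.
\end{proof}

\section{Conclusions and outlook}\label{sec:concl}

The relation among the cup product, the Liouville action and the
determinant of cohomology holds for all proper maps of complex manifolds.
Its proof requires neither divisors nor a K\"ahler metric. In top degree
it is integral, and it determines the rest of the Riemann--Roch formula
for the determinant up to torsion.

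Some natural statements are not proved here. Theorem~\ref{thm:RR} is only
rational, and we do not find the optimal denominators. We do not treat the
higher Chern characters of $R\pi_*E$ in Deligne cohomology. Our bases and
our metrics are smooth, so the singular metrics of \cite{Ald2} are not
covered. Finally, for a submersion, we have not identified the limiting
spectral metric with the Quillen metric of the fibers. This would call for
an immersion formula in the manner of \cite{BL} without the K\"ahler
hypothesis.

\appendix

\section{The semiclassical expansion}\label{sec:app}

We prove Proposition~\ref{prop:limit}. All estimates are locally uniform
on $T$.

\subsection{Localization}

The derivative $\nabla_1D$ is a self-adjoint bundle map. Put
$A=D^2+\nu h\nabla_1D$, with $|\nu|\le1$. Let $Y$ denote one of
$\nabla_2D$, $\cR_{12}$, $h\delb$, $h\delb^*$. By \eqref{eq:est}, for small
$h$ we have $\langle Au,u\rangle\ge3\|u\|^2$ whenever $u$ vanishes on
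$M_0$. A real function $\chi$, smooth on $\overline M$, preserves the
domain of $D$, and as quadratic forms
\begin{equation}\label{eq:ims}
 \langle A\chi u,\chi u\rangle
 =\re\langle Au,\chi^2u\rangle+h^2\bigl\||d\chi|\,u\bigr\|^2 .
\end{equation}

Take $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in a small
neighborhood of $M_0$ and equals $1$ near $M_0$. Then
$A\ge\chi_1A\chi_1+3\chi_2^2-Ch^2$. On the spectral subspace of $A$ for
$(-\infty,2]$, the map $u\mapsto\chi_1u$ is therefore injective, and its
image satisfies $\langle A\chi_1u,\chi_1u\rangle\le3\|\chi_1u\|^2$. By
G\aa rding's inequality and the min-max principle, this subspace has
dimension $O(h^{-2N})$. In particular the hypotheses of
Section~\ref{sec:lines} hold.

Let $u$ be a unit eigenvector with eigenvalue at most $2$, and let $\chi$
vanish near $M_0$. By \eqref{eq:ims},
$\|\chi u\|\le h\||d\chi|\,u\|$. Iterating with nested cutoffs, we find
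that $\chi u$, and then $D\chi u$, are $O(h^\infty)$. Hence
\[
 \Str\bigl(f(A)Y\bigr)=\Str\bigl(f(A)Y\chi_1\bigr)+O(h^\infty).
\]

Near the support of $\chi_1$, the operator $A$ is a semiclassical
differential operator with scalar principal symbol $|\xi|^2+|v|^2$. Its
resolvent has a properly supported interior parametrix, with errors that
are $O(h^j|\im z|^{-k_j})$ in trace norm for every $j$. The
Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} then gives a complete
expansion of $\Str(f(A)Y)$ in powers of $h$, beginning with $h^{-2N}$. The
coefficients are integrals over $T^*M$ of expressions obtained from the
parametrix by symbol calculus, supported in $|\xi|^2+|v|^2\le1$.

The expansion is uniform in $\nu$. The second $\nu$-derivative of
$\Str(f(A)Y)$ is polynomially bounded in $h^{-1}$. To see this, write
$f=f\tilde f^2$ with $\tilde f\in C_c^\infty(-2,2)$; each term of the
Leibniz rule contains an undifferentiated factor of rank $O(h^{-2N})$. So
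the expansion may be differentiated once in $\nu$. We conclude that both
terms of \eqref{eq:curv}, and the supertraces in (ii), are computed up to
$O(h^\infty)$ by the symbol calculus.

\subsection{Computation of the leading term}

Let $c^j$ be Clifford multiplication on $\Lambda^{0,\bullet}$ by an
oriented orthonormal coframe, with $(c^j)^2=-1$. We have
$D_0=\sum c^j\nabla_j+Q$, where $Q$ is an odd endomorphism of
$\Lambda^{0,\bullet}$ expressing the torsion. It anticommutes with $V$.
Therefore
\begin{equation}\label{eq:lich}
 D^2=h^2\nabla^*\nabla+|v|^2+h\sum c^j\nabla_jV
 +\frac{h^2}2\sum c^ic^j\cR_{ij}+h^2\Bigl(\sum a_j\nabla_j+a_0\Bigr),
\end{equation}
where $\cR$ is the curvature of $\Lambda E^*$, and the $a_j$ act on
$\Lambda^{0,\bullet}$ alone. For a direction $\partial_a$ in $T$,
\[
 \nabla_aD=\nabla_aV+h\sum c^j\cR_{aj}.
\]

We compute the trace density at a point $x_0$. Choose coordinates centered
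and orthonormal at $x_0$, and trivialize $E$ by radial parallel transport.
The connection form of $\Lambda E^*$ is then
$\frac12\sum x^i\cR_{ij}\,dx^j+O(|x|^2)$, and it is at most quadratic in the
$2r$ Clifford generators $\gamma_k$ of $\Lambda E^*$. Expand all symbols in
Taylor series in $x$, and give the monomial
\[
 h^k\,x^\alpha\,\gamma_{k_1}\cdots\gamma_{k_l}
 \qquad\text{the weight}\qquad k+|\alpha|-l .
\]
The variable $\xi$ and the endomorphisms of $\Lambda^{0,\bullet}$ have
weight zero. Composition of symbols respects the resulting filtration,
since each $x$-derivative comes with a factor $h$.

By \eqref{eq:lich}, the operator $D^2$ has weight at least $0$, and so does
the parametrix of its resolvent. The operators $h\delb$ and $h\delb^*$ have
weight at least $0$, the $\nabla_aD$ at least $-1$, and $\cR_{12}$ at least
$-2$. The supertrace requires all $2r$ generators. So a term of weight at
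least $-j$, evaluated at $x=0$, contributes $O(h^{2r-j-2N})$ to the
density. For (ii) we have $j=1$, and for \eqref{eq:curv} we have $j=2$.
This proves (ii), and (i) for $r>N+1$.

Let $r=N+1$. Up to $O(h)$, only the lowest weight contributes to
\eqref{eq:curv}. We may thus treat the $\gamma_k$ as anticommuting, and
replace $D^2$ by
\begin{equation}\label{eq:model}
 -\sum_j\Bigl(h\partial_j+\frac h2\sum_i x^i\cR_{ij}\Bigr)^2+|v|^2
 +h\sum c^j\nabla_jV+\frac{h^2}2\sum c^ic^j\cR_{ij},
\end{equation}
with the coefficients frozen at $x_0$. The terms containing the $a_j$ have
disappeared. With odd variables $dt^a$, formula \eqref{eq:curv} is the
part of degree two of
\[
 \Str f_1\Bigl(D^2+\sum dt^a\,\nabla_aD+\frac12\sum dt^adt^b\,\cR_{ab}\Bigr).
\]

In this expression each $\gamma_k$ is accompanied by exactly one factor
$c^j$ or $dt^a$, except in the terms $x^i\cR_{ij}$ of \eqref{eq:model},
where it is accompanied by none. A nonzero contribution has exactly $2N+2$
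factors $\gamma_k$ and two factors $dt^a$. It also needs at least $2N$
factors $c^j$, for the supertrace on $\Lambda^{0,\bullet}$. Hence the terms
$x^i\cR_{ij}$ do not contribute. Moreover exactly $2N$ factors $c^j$ occur,
so they too may be treated as anticommuting.

What remains has constant coefficients. After the substitution
$hc^j\mapsto dx^j$, its symbol is $|\xi|^2+|v|^2+\nabla V+\cR$, where
$\nabla V$ and $\cR$ are now the full forms on $M\times T$. We have
\[
 \Str(c^1\cdots c^{2N})=(-2i)^N,\qquad
 \frac1{(2\pi)^{2N}}\int_{\RR^{2N}}f_1(|\xi|^2+y)\,d\xi
 =\Bigl(\frac{-1}{4\pi}\Bigr)^Nf_{N+1}(y).
\]
It follows that
\[
 \Omega=\Bigl(\frac i{2\pi}\Bigr)^N\int_M
 \Bigl[\Str f_{N+1}\bigl(|v|^2+\nabla V+\cR\bigr)\Bigr]^{(2N+2)}+O(h).
\]
By \eqref{eq:thom}, this is assertion (i) for $r=N+1$. \qed

\end{document}
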